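\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calF}{\mathcal F}
\newcommand{\calA}{\mathcal A}
\newcommand{\calS}{\mathcal S}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\1}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Random matrix statistics for the perturbed oscillator]{Perturbations of the planar harmonic oscillator: Random matrix statistics of the eigenvalues}
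\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the high-energy spectrum of the two-dimensional harmonic oscillator plus a potential given by a random Hermite series. For almost every such potential the level spacings, in units of the local mean spacing, are distributed as in the Gaussian orthogonal ensemble. The potentials can be taken in the Schwartz class, and they are dense there. We thus obtain individual Schr\"odinger operators in the plane, with smooth potential, that have Wigner--Dyson statistics. The proof rests on the Laguerre function formula for the compression of a potential to one energy level. We also show that almost all eigenfunctions have sup norm of essentially the least possible order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The isotropic harmonic oscillator is the operator
\[
H_0=-\Delta+|x|^2\qquad\text{on }L^2(\R^2).
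\]
Its eigenvalues are $E_n=2n+2$, $n=0,1,\ldots$, and $E_n$ has multiplicity $N=n+1$. If $V$ is a real potential that decays at infinity, the spectrum
\[
\lambda_1\le\lambda_2\le\cdots\qquad\text{of}\qquad H=H_0+V
\]
consists at high energy of clusters of $N$ eigenvalues near $E_n$.

The distribution of a cluster as a whole is governed by the compression of $V$ to the unperturbed eigenspace. This principle goes back to Weinstein \cite{W}; see \cite{GUW} for the oscillator and \cite{PRV} for the Landau Hamiltonian. In \cite{HPUV} the compression to a high Landau level was computed in terms of Laguerre functions, with the following consequence.

\begin{theorem}[Hernandez-Duenas, P\'erez-Esteva, Uribe, Villegas-Blas]
Let $V\in\calS(\R^2)$ and $\mathcal E>0$, and let $\widetilde V(y)$ be the mean of $V$ on the circle of radius $\sqrt{\mathcal E/2}$ about $y$. Put
\[
L_\hbar=\tfrac12(-i\hbar\partial_1+x_2)^2+\tfrac12(-i\hbar\partial_2-x_1)^2+\hbar^2V,\qquad \hbar=\mathcal E/(2n+1).
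\]
If $f\in C_0^\infty(\R)$ and $f(0)=0$, then
\[
\lim_{n\to\infty}\hbar\tr f\bigl(\hbar^{-2}(L_\hbar-\mathcal E)\bigr)=\frac1\pi\int_{\R^2}f(\widetilde V(y))\,dy .
\]
\end{theorem}

Here we apply the same reduction to a problem on a much finer scale, that of the gaps between consecutive eigenvalues. Bohigas, Giannoni and Schmit \cite{BGS} proposed that the gaps of a single quantum Hamiltonian with as few as two degrees of freedom can follow the laws of the Gaussian orthogonal ensemble (GOE), and conjectured that they do so when the classical motion is chaotic and reversible. The lack of a proof for any individual system is a long-standing difficulty of the subject; see \cite{R1} and, for the present situation, \cite{Moy}. To our knowledge even the existence question has been open: \emph{is there a smooth potential $U$ on $\R^d$, $d\ge2$, such that the spectrum of $-\Delta+U$ has GOE statistics?} We show that there is, and that such potentials are dense among the Schwartz perturbations of $|x|^2$ in the plane.

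To formulate this, let $\Gamma$ be an $N\times N$ GOE matrix, normalized by $\E\,\Gamma_{ab}^2=(1+\delta_{ab})/N$. Take $k$ consecutive gaps of $\Gamma$ starting at an index $i\in[\eps N,(1-\eps)N]$, and multiply them by $N$ times the semicircle density at its $i/N$-quantile. As $N\to\infty$ this vector converges in law, uniformly in $i$, to a probability measure $p_k$ on $(0,\infty)^k$ \cite{Me,EY}. The measure $p_1$ is the Gaudin--Mehta distribution. For the operator $H$ we define the local mean spacing and the normalized gaps by
\begin{equation}\label{unfold}
\begin{gathered}
d_j=\frac{\lambda_{j+b_j}-\lambda_j}{b_j},\qquad b_j=\lfloor j^{1/4}\rfloor,\\
s_j^{(k)}=d_j^{-1}\,(\lambda_{j+1}-\lambda_j,\ \ldots,\ \lambda_{j+k}-\lambda_{j+k-1}),
\end{gathered}
\end{equation}
with $s_j^{(k)}=0$ if $d_j=0$. We say that $H$ \emph{has GOE statistics} if
\begin{equation}\label{goe}
\lim_{J\to\infty}\frac1J\sum_{j\le J}\varphi\bigl(s_j^{(k)}\bigr)=\int\varphi\,dp_k
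\end{equation}
for every $k$ and every bounded continuous function $\varphi$ on $\R^k$.

Let $h_a$ be the normalized Hermite functions on $\R$. The functions
\[
\psi_\alpha(x)=\sqrt2\,h_{\alpha_1}(\sqrt2x_1)\,h_{\alpha_2}(\sqrt2x_2),\qquad\alpha\in\mathbb N_0^2,
\]
form an orthonormal basis of $L^2(\R^2)$. Given exponents $\kappa_1,\kappa_2,\ldots\ge5$ and independent standard Gaussian variables $g_\alpha$, set
\begin{equation}\label{series}
V=\sum_\alpha w_{|\alpha|}\,g_\alpha\psi_\alpha,\qquad w_m=\prod_{j=1}^m\Bigl(\frac j{j+1}\Bigr)^{\kappa_j}.
\end{equation}
Constant exponents $\kappa_j=K$ give $w_m=(m+1)^{-K}$. If $\kappa_j\to\infty$, then $w_m$ decays faster than any power. In that case $V$ is almost surely a Schwartz function, and its law has full support in the real Schwartz space.

\begin{theorem}\label{Main}
There is a nondecreasing sequence $\kappa_j^*\to\infty$ with the following property. If $\kappa_j\ge5$ for all $j$ and $\kappa_j\le\kappa_j^*$ for all large $j$, then for almost every potential \eqref{series} the operator $H_0+V$ has GOE statistics. Moreover, \eqref{goe} holds with the average taken over the $n$-th cluster alone, as $n\to\infty$.
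\end{theorem}

The theorem covers $w_m=(m+1)^{-K}$ for every $K\ge5$. Letting $\kappa_j\to\infty$ we get:

\begin{corollary}
The real potentials $V$ for which $-\Delta+|x|^2+V$ has GOE statistics are dense in $\calS(\R^2;\R)$.
\end{corollary}

We point out three limitations. No classical chaos is assumed or proved, so the conjecture of \cite{BGS} for chaotic flows is not settled here. The sequence $\kappa_j^*$ comes from a diagonal argument and is not explicit. Finally, since the spectrum is clustered, the gaps have to be compared with the local mean spacing and not with the leading term of the Weyl law. The ratios of consecutive gaps need no normalization, and by the case $k=2$ they also have the GOE distribution.

Earlier theorems on random matrix statistics for Schr\"odinger operators and related models concern families of operators in which a parameter tends to a limit. These include long boxes with vanishing disorder \cite{VV}, one-dimensional decaying potentials on growing intervals \cite{KVV}, band matrices \cite{DYYY}, and large random regular graphs with or without disorder \cite{O1,O2}. For Laplacians on surfaces of large genus \cite{R2}, and for $\hbar$-dependent random perturbations of chaotic systems \cite{Moy}, the results concern smoothed counting functions and do not resolve individual gaps. In one dimension one can also fit a potential to a given list of levels \cite{WVFS}. In Theorem \ref{Main} the operator is two-dimensional, it is chosen once, and only the energy tends to infinity.

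The idea of the proof is to run the reduction of \cite{HPUV} backwards. The Laguerre formula shows that every real symmetric matrix on the $n$-th eigenspace is the compression of a potential, with good control of norms. Hence the terms of \eqref{series} of degree at most $2n$ put a full GOE matrix of size $w_{2n}$ into the $n$-th cluster. This size is extremely small. But the terms of low degree, which are far larger, live near the origin and affect only a small fraction of the cluster. The use of a GOE component to prove universality goes back to Johansson \cite{J} (in the Hermitian case), and we rely on the theorems of Landon and Yau \cite{LY}. Splitting such a component off a correlated Gaussian matrix is also a known device; see \cite{AEK}.

In \S2 we prove the lemma on compressions. In \S3 we replace the cluster by a finite matrix and show that the lemma survives the distortion of the eigenspace. We analyze this matrix in \S4 and prove Theorem \ref{Main} in \S5. In \S6 we estimate the eigenfunctions. The appendix contains the facts about free convolution that we use.

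\section{The main lemma}

Let $\calH_n$ be the real eigenspace of $H_0$ for $E_n$ and let $P_n$ be the orthogonal projector onto it. We write $P=P_n$ and $N=n+1$ throughout. Let $\Sym_n$ be the space of symmetric operators on $\calH_n$, with the Hilbert--Schmidt norm. Let $\calF_n\subset L^2(\R^2)$ be the real span of the $\psi_\alpha$ with $|\alpha|\le2n$. It consists of the polynomials of degree at most $2n$ times $e^{-|x|^2}$.

If $B\in\Sym_n$ has kernel $B(x,y)$, then $B(x,x)$ belongs to $\calF_n$. The map $B\mapsto B(x,x)$ is therefore the adjoint of
\[
\Lambda_0:\calF_n\to\Sym_n,\qquad\Lambda_0f=PfP .
\]

\begin{lemma}\label{MainLemma}
For every $B\in\Sym_n$,
\[
\norm{\Lambda_0^*B}_2^2=\int_{\R^2}B(x,x)^2\,dx\ \ge\ \frac1{8\pi N}\norm B_\HS^2 .
\]
\end{lemma}

\begin{proof}
For $0\le a\le n$, let $e_a^\theta$ be the function $h_a(x_1)h_{n-a}(x_2)$ rotated through the angle $\theta$. For each $\theta$ these functions form a real orthonormal basis of $\calH_n$. Let $\ell_a(t)=e^{-t/2}L_a(t)$ be the Laguerre functions, which are orthonormal on $(0,\infty)$. We use the classical identity
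\[
\inner{h_a}{e^{irs}h_a}_{L^2(\R,ds)}=\ell_a(r^2/2),
\]
which is the Fourier transform of the formula in \cite[Appendix A]{HPUV}. If $\xi=r(\cos\theta,\sin\theta)$, then $e^{i\xi\cdot x}$ acts only on the first factor of $e_a^\theta$. Orthogonality of the second factors gives
\begin{equation}\label{laguerre}
Pe^{i\xi\cdot x}P\,e_a^\theta=\ell_a(r^2/2)\,e_a^\theta .
\end{equation}
For any operator $B$ on $\calH_n\otimes\C$ it follows that
\[
\int B(x,x)e^{i\xi\cdot x}dx=\sum_a\ell_a(r^2/2)\inner{e_a^\theta}{Be_a^\theta}.
\]
Let $D_\theta B$ be the diagonal part of $B$ in the basis $(e_a^\theta)$, and let $\overline D$ be the mean of the projectors $D_\theta$ over $\theta\in[0,2\pi]$. With $t=r^2/2$ we have $d\xi=dt\,d\theta$, so Plancherel's theorem gives
\begin{equation}\label{planch}
\int|B(x,x)|^2dx=\frac1{4\pi^2}\int_0^{2\pi}\norm{D_\theta B}_\HS^2\,d\theta=\frac1{2\pi}\inner B{\overline DB}_\HS .
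\end{equation}

We diagonalize $\overline D$ by the multipole decomposition familiar from spin tomography \cite{NY}. The creation operators identify $\calH_n\otimes\C$ with the $n$-th symmetric power of $\C^2$, an irreducible representation of $SU(2)$. The $e_a^\theta$ are weight vectors, with distinct weights, for the torus generated by $i(\cos2\theta\,\sigma_3+\sin2\theta\,\sigma_1)$, where $\sigma_1,\sigma_3$ are Pauli matrices. Thus $D_\theta$ projects onto the operators fixed by this torus. In $SO(3)$ the torus becomes the group of rotations about an axis $\omega_\theta$, and $\omega_\theta\cdot\omega_{\theta'}=\cos2(\theta-\theta')$.

Under conjugation, the operators on $\calH_n\otimes\C$ decompose as $\bigoplus_{l=0}^n\mathcal V_l$, where $\mathcal V_l$ is equivalent to the spherical harmonics of degree $l$. On $\mathcal V_l$, the map $D_\theta$ projects onto the unit zonal harmonic $z_\theta$ with pole $\omega_\theta$. The scalar product $\inner{z_\theta}{z_{\theta'}}$ is the $l$-th Legendre polynomial evaluated at $\cos2(\theta-\theta')$, so \cite[\S4.9]{Sz}
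\[
\inner{z_\theta}{z_{\theta'}}=\sum_{j=0}^la_ja_{l-j}\,e^{2i(l-2j)(\theta-\theta')},\qquad a_j=4^{-j}\binom{2j}j .
\]
The nonzero eigenvalues of $\overline D$ on $\mathcal V_l$ are those of this Gram kernel on $L^2(d\theta/2\pi)$, namely the $l+1$ numbers $a_ja_{l-j}$. Each of them is at least $a_n^2\ge1/(4N)$.

In particular $\overline D$ has rank $\sum_{l\le n}(l+1)=N(N+1)/2$. It annihilates the antisymmetric matrices, because the $e_a^\theta$ are real. By counting dimensions, these make up its whole kernel. Hence $\overline D\ge1/(4N)$ on symmetric matrices, and \eqref{planch} gives the lemma.
\end{proof}

\section{Reduction to a finite matrix}

This section is deterministic. Its constants are absolute, and $n$ is assumed large. We put
\[
\chi(x)=(1+|x|^2)^{-1},\qquad[f]=\sup\chi^{-2}|f|,\qquad R_0(z)=(H_0-z)^{-1}.
\]
Let $\calA_n$ be the annulus $\frac14\le|z-E_n|\le1$, and let $\1_r$ be the indicator function of the disc $|x|\le r$.

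\subsection{The unperturbed resolvent}

In dimension two $P_m(x,x)\le C$ for all $m$ and $x$; this is the case $p=\infty$ of the eigenfunction bounds in \cite{KT}. Equivalently,
\begin{equation}\label{sup}
\norm{fP_m}_\HS\le C\norm f_2 .
\end{equation}
We also need the standard local bounds
\begin{equation}\label{local}
\norm{\1_rP_m}^2\le Cr(m+1)^{-1/2}\quad(r\ge1),\qquad\norm{\chi P_m}^2\le C(m+1)^{-1/2}.
\end{equation}
To prove them, recall that $|h_a(s)|\le C(a+1)^{-1/4}$ for $|s|\le\sqrt a$. Hence $\int_{-r}^rh_a^2\le Cr(a+1)^{-1/2}$ for all $r\ge1$. Split a function $\sum_a c_ah_a(x_1)h_{m-a}(x_2)$ into the terms with $a\ge m/2$ and the rest. Integrate the square of the first part over the strip $|x_1|\le r$, and that of the second over $|x_2|\le r$. This gives the first bound, and the second follows by summing over dyadic $r$.

\begin{lemma}\label{free}
For $z\in\calA_n$ and $f\in L^2\cap L^\infty$,
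\begin{gather}
\norm{\chi R_0\chi}\le CN^{-1/2}\log N,\qquad\norm{\chi R_0}+\norm{R_0\chi}\le CN^{-1/4},\label{r1}\\
\norm{fR_0}_\HS\le C\norm f_2,\label{r2}\\
\norm{\chi R_0fP}_\HS\le CN^{-2/7}\log N\,\norm f_2 .\label{r3}
\end{gather}
\end{lemma}

\begin{proof}
As in \cite[Lemma 2.1]{HPUV}, we expand $R_0=\sum_m(E_m-z)^{-1}P_m$. On $\calA_n$ we have $|E_m-z|\ge c(1+|m-n|)$, and
\[
\sum_m\frac{(m+1)^{-1/2}}{1+|m-n|}\le C\,\frac{\log N}{\sqrt N},\qquad\sum_m\frac{(m+1)^{-1/2}}{(1+|m-n|)^2}\le\frac C{\sqrt N}.
\]
Applying \eqref{local} to the terms of $\chi R_0\chi$ and $\chi R_0R_0^*\chi$ gives \eqref{r1}, and \eqref{sup} gives \eqref{r2}. In the same way,
\begin{equation}\label{inner}
\norm{\chi R_0\1_r}\le Cr^{1/2}N^{-1/2}\log N\qquad(r\ge1).
\end{equation}

Next we claim that the kernel of $R_0$ satisfies
\begin{equation}\label{kernel}
|R_0(z;x,y)|\le Cd^{-2/3},\qquad d=\min(|x-y|,|x+y|)>0.
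\end{equation}
The spectrum of $H_0$ consists of even integers, so
\[
2i(e^{i\pi z}-1)R_0(z)=\int_0^{2\pi}e^{i\tau z/2}e^{-i\tau H_0/2}\,d\tau ,
\]
and $|e^{i\pi z}-1|\ge c$ on $\calA_n$. By Mehler's formula the integrand has kernel $(2\pi i\sin\tau)^{-1}e^{-\tau\im z/2}e^{i\phi(\tau)}$, where
\[
\phi(\tau)=\frac\tau2\re z+\frac{|x-y|^2}4\cot\frac\tau2-\frac{|x+y|^2}4\tan\frac\tau2 .
\]
Since $\cot'''\le-2\csc^4$ and $\tan'''\ge2\sec^4$, we have $|\phi'''|\ge cd^2\sin^{-4}\tau$. Consider a dyadic interval at distance comparable to $2^{-j}$ from $\{0,\pi,2\pi\}$. By van der Corput's lemma it contributes at most $C2^j(d^22^{4j})^{-1/3}=Cd^{-2/3}2^{-j/3}$. The corresponding series of operators converges in norm, and summing over $j$ proves \eqref{kernel}.

Now let $r\ge2$ and write
\[
\chi R_0fP=\chi R_0\1_rfP+\chi\1_{r/2}R_0(1-\1_r)fP+\chi(1-\1_{r/2})R_0(1-\1_r)fP .
\]
We estimate the first term by \eqref{inner} and \eqref{sup}. For the second we use \eqref{kernel} with $d\ge r/2$, and $\chi\in L^2$. For the third we use $\norm{R_0}\le4$ and \eqref{sup}. This gives
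\[
\norm{\chi R_0fP}_\HS\le C\bigl(r^{1/2}N^{-1/2}\log N+r^{-2/3}+r^{-2}\bigr)\norm f_2 .
\]
The choice $r=N^{3/7}$ proves \eqref{r3}.
\end{proof}

\subsection{The perturbed eigenspace}

Let $V'$ be a real potential with
\begin{equation}\label{size}
[V']\le\log N,
\end{equation}
and let $H'=H_0+V'$. Put $J_n=n(n+1)/2$, the number of eigenvalues of $H_0$ below $E_n$.

\begin{lemma}\label{proj}
The operator $H'$ has no spectrum in $\calA_n$. It has $J_n$ eigenvalues below $E_n-1$ and $N$ eigenvalues in $(E_n-\frac14,E_n+\frac14)$. The spectral projector $\Pi$ of the latter satisfies $\norm{\Pi-P}\le CN^{-1/2}\log N$. For $f\in L^2\cap L^\infty$,
\begin{gather}
\norm{f\Pi}_\HS\le C\norm f_2,\label{p1}\\
\norm{(\Pi-P)fP}_\HS+\norm{\Pi f\Pi-PfP}_\HS\le N^{-0.53}\norm f_2 .\label{p2}
\end{gather}
\end{lemma}

\begin{proof}
Let $v=\chi^{-2}V'$. By \eqref{r1}, for $z\in\calA_n$ the operator $t(z)=v(1+\chi R_0\chi v)^{-1}$ exists and has norm at most $2\log N$. Hence
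\[
(H'-z)^{-1}=R_0-R_0\chi\,t(z)\,\chi R_0 .
\]
The same holds with $sV'$ in place of $V'$ for $0\le s\le1$, so the eigenvalue counts follow by continuity in $s$. Moreover
\[
\Pi-P=\frac1{2\pi i}\oint_{|z-E_n|=1}R_0\chi\,t(z)\,\chi R_0\,dz .
\]
Lemma \ref{free} now gives the bound on $\norm{\Pi-P}$, together with
\begin{align*}
\norm{f(\Pi-P)}_\HS&\le CN^{-1/4}\log N\,\norm f_2,\\
\norm{(\Pi-P)fP}_\HS&\le CN^{-15/28}\log^2N\,\norm f_2 .
\end{align*}
The first of these implies \eqref{p1}. It also implies
\[
\norm{(\Pi-P)f(\Pi-P)}_\HS\le CN^{-3/4}\log^2N\,\norm f_2 .
\]
Since $15/28>0.53$, we obtain \eqref{p2}.
\end{proof}

On $\calH_n$ let $S=(P\Pi P)^{1/2}$, so that $\frac12\le S\le1$. Then $U=\Pi PS^{-1}$ is a real isometry of $\calH_n$ onto the range of $\Pi$. Since $\Pi$ commutes with $H'$ and $(H'-E_n)P=V'P$,
\begin{equation}\label{eff}
U^*(H'-E_n)U=S^{-1}P\Pi V'PS^{-1}.
\end{equation}
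The exponent in \eqref{p2} exceeds $1/2$, and this lets us carry the main lemma over to $\Pi$.

\begin{corollary}\label{onto}
The map $\Lambda:\calF_n\to\Sym_n$ given by $\Lambda f=U^*fU$ satisfies $\Lambda\Lambda^*\ge1/(32N)$.
\end{corollary}

\begin{proof}
Let $\Lambda_1f=P\Pi f\Pi P$. By Lemma \ref{MainLemma} and \eqref{p2},
\[
\norm{\Lambda_1^*B}_2\ge\bigl((8\pi N)^{-1/2}-N^{-0.53}\bigr)\norm B_\HS\ge(32N)^{-1/2}\norm B_\HS .
\]
Finally, $\Lambda^*B=\Lambda_1^*(S^{-1}BS^{-1})$ and $\norm{S^{-1}BS^{-1}}_\HS\ge\norm B_\HS$.
\end{proof}

\begin{lemma}\label{schur}
Let $Z$ be a real potential with $\norm Z_\infty\le1/8$. For $1\le i\le N$, the eigenvalue of $H'+Z$ with index $J_n+i$ differs from the $i$-th eigenvalue of $U^*(H'+Z)U$ by at most $3\norm Z_\infty^2$.
\end{lemma}

\begin{proof}
Let $\lambda$ be real with $|\lambda-E_n|\le1/2$. The compression of $H'+Z-\lambda$ to the range of $1-\Pi$ has exactly $J_n$ negative eigenvalues, and its inverse has norm less than $3$. So the number of eigenvalues of $H'+Z$ below $\lambda$ equals $J_n$ plus the number of negative eigenvalues of the Schur complement. The Schur complement differs from $\Pi(H'+Z-\lambda)\Pi$ by at most $3\norm Z_\infty^2<1/8$ in norm. All eigenvalues of $U^*(H'+Z)U$ lie within $3/8$ of $E_n$, and the claim follows.
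\end{proof}

\section{Analysis of the reduced matrix}

We return to the random potential \eqref{series}. Fix $K\ge5$ and $0<\eps<1/30$, and assume that
\begin{equation}\label{K}
\kappa_j\ge5\ \text{ for all }j,\qquad\kappa_j\le K\ \text{ for }j\le2n .
\end{equation}
An event holds \emph{with overwhelming probability} if for every $p$ its probability is at least $1-N^{-p}$ once $n\ge n_0(p)$. From now on constants, error terms and thresholds $n_0$ may depend on $K$, $\eps$ and fixed test functions. They are uniform over all exponents satisfying \eqref{K}.

\subsection{The GOE component}

Put $w=w_{2n}$, so that
\[
(2n+1)^{-K}\le w\le(2n+1)^{-5}.
\]
Since $w_m\ge w$ for $m\le2n$, we may realize $V$ as a sum of independent Gaussian fields
\[
V=V'+Z,\qquad Z=w\sum_{|\alpha|\le2n}g'_\alpha\psi_\alpha .
\]
Here the $g'_\alpha$ are independent standard Gaussians, and the coefficients of $V'$ are independent with variances at most $w_{|\alpha|}^2$. This realization depends on $n$. That does no harm, as we only estimate probabilities for one $n$ at a time.

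By the Sobolev embedding, $[\sum c_\alpha\psi_\alpha]^2\le C\sum(1+|\alpha|)^6c_\alpha^2$. Also $\sum_m(m+1)^7w_m^2\le C$. So $V$ is almost surely bounded, and by Gaussian concentration \eqref{size} holds with overwhelming probability. We work on this event and use the notation of \S3.

With overwhelming probability $\norm Z_2\le CwN$. Since $P_m(x,x)\le C$, we have $\sum_{|\alpha|\le2n}\psi_\alpha^2\le CN$, and therefore
\begin{equation}\label{Z}
\norm Z_\infty\le CwN^{3/2}\le CN^{-7/2},\qquad\norm Z_\infty^2/w\le CN^{-2}.
\end{equation}
Define the \emph{reduced matrix}
\[
M=\frac8w\,U^*(H-E_n)U=\frac8w\,U^*(H'-E_n)U+\frac8w\,\Lambda Z ,
\]
and let $\mu_1\le\cdots\le\mu_N$ be its eigenvalues. By Lemma \ref{schur} and \eqref{Z}, with overwhelming probability
\begin{equation}\label{cluster}
\frac8w\,(\lambda_{J_n+i}-E_n)=\mu_i+O(N^{-2}),\qquad1\le i\le N .
\end{equation}

\begin{proposition}\label{divisible}
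On an enlarged probability space $M=A+\Gamma$, where $\Gamma$ is a GOE matrix independent of the pair $(V',A)$.
\end{proposition}

\begin{proof}
The GOE is the centered Gaussian vector in $\Sym_n$ whose covariance is $2/N$ times the identity. Given $V'$, the matrix $8\Lambda Z/w$ is a centered Gaussian vector with covariance $64\Lambda\Lambda^*$. By Corollary \ref{onto} this covariance is at least $2/N$. So we may write $8\Lambda Z/w=Y+\Gamma$, where, given $V'$, the two terms are independent Gaussians with covariances $64\Lambda\Lambda^*-2/N$ and $2/N$. The conditional law of $\Gamma$ given $(V',Y)$ is then always the GOE. Take $A=\frac8wU^*(H'-E_n)U+Y$.
\end{proof}

\subsection{Localization}

The norm of $A$ can be very large. We now show that most of its eigenvalues are nevertheless of the same order as those of $\Gamma$.

\begin{proposition}\label{tight}
There is $D=D(K,\eps)\ge20$ such that, with overwhelming probability,
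\begin{equation}\label{A}
\begin{gathered}
\norm A\le N^D,\\
A\text{ has at most }2\eps N\text{ eigenvalues outside }[-D,D].
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
With overwhelming probability $\norm\Gamma\le3$ and $\norm M\le8/w$, which gives the first bound.

For the second, put $\delta=\eps^2/100$. Split $V'=V_1+V_2$, where $V_1$ contains the terms with $|\alpha|\le\delta n$. By \eqref{K}, $w_m\le Cw\min(1,(N/m)^5)$ for $m>\delta n$. Hence, for $f=V_2$ and for $f=Z$,
\[
\E\norm f_2^2\le Cw^2N^2,\qquad\E\norm{PfP}_\HS^2\le Cw^2\int P(x,x)^2dx\le Cw^2N .
\]
By \eqref{sup}, both norms are $Cw$-Lipschitz functions of the underlying standard Gaussians. So with overwhelming probability they are at most $CwN$ and $Cw\sqrt N$ respectively. Then \eqref{p2} gives
\begin{equation}\label{high}
\norm{\Pi V_2P}_\HS+\norm{U^*ZU}_\HS\le Cw\sqrt N .
\end{equation}

To treat $V_1$ we use the orthonormal basis $\phi_l$ of $\calH_n\otimes\C$ indexed by the angular momentum $l=-n,-n+2,\ldots,n$. For $l\ge0$, $n=2j+l$ and $t=|x|^2$,
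\[
|\phi_{\pm l}(x)|^2=\frac{j!}{\pi(j+l)!}\,t^le^{-t}L_j^{(l)}(t)^2\le\frac{(nt)^l}{(l!)^2},
\]
by the classical inequality $|L_j^{(l)}(t)|\le\binom{j+l}je^{t/2}$. Since $l!\ge(l/e)^l$,
\[
|\phi_l(x)|^2\le e^{-\eps n}\qquad\text{if }|l|\ge\eps n\text{ and }|x|^2\le e^{-3}\eps^2n .
\]
Outside this disc $V_1$ is exponentially small. Indeed, Mehler's formula gives $\sum_\alpha2^{-|\alpha|}\psi_\alpha(x)^2=\frac8{3\pi}e^{-2|x|^2/3}$, so for $|x|^2\ge e^{-3}\eps^2n$,
\[
V_1(x)^2\le2^{\delta n}e^{-2|x|^2/3}\norm{V_1}_2^2\le e^{-\eps^2n/50}\norm{V_1}_2^2 .
\]
Let $Q$ project onto the span of the $\phi_l$ with $|l|\ge\eps n$. By \eqref{size}, $\norm{V_1}_2\le\norm{V'}_2\le C\log N$. The last two bounds and $w\ge(2n+1)^{-K}$ give, for large $n$,
\begin{equation}\label{low}
\norm{V_1Q}_\HS\le C\sqrt N\,e^{-\eps^2n/100}\log N\le w .
\end{equation}

Now insert $V'P=V_1(P-Q)+V_1Q+V_2P$ in \eqref{eff}. By \eqref{high} and \eqref{low}, $A=M-\Gamma$ is the sum of a matrix of rank at most $\eps n+1$ and a matrix of Hilbert--Schmidt norm at most $C\sqrt N$. So at most $\eps n+1+C^2N/D^2$ singular values of $A$ exceed $D$. It remains to take $D$ large.
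\end{proof}

\section{Proof of Theorem \ref{Main}}

\subsection{Matrices with a GOE component}

For a symmetric $N\times N$ matrix $X$, let $\nu_X$ be its empirical eigenvalue distribution and let $m_X(z)=N^{-1}\tr(X-z)^{-1}$. We write $\nu\boxplus\mathrm{sc}_t$ for the free convolution of $\nu$ with the semicircle law of variance $t$; see Appendix \ref{app}. Set
\[
y_*=N^{-1/10},\qquad T=N^{-2\eps},\qquad L=N^{-\eps}.
\]
Given constants $c_0,D>0$, we call $X$ \emph{regular at} $E$ if $\norm X\le N^{D+1}$ and
\[
c_0\le\im m_X(E'+iy)\le1/c_0\qquad\text{for }|E'-E|\le L,\quad y_*\le y\le10 .
\]
We quote the following results for this choice of scales.

\begin{theorem}[Landon--Yau; Bourgade--Huang--Yau]\label{DBM}
Let $X$ be deterministic and regular at $E$. Let $\widetilde\rho$ be the density of $\nu_X\boxplus\mathrm{sc}_T$, let $\gamma_i$ be its smallest $i/N$-quantile, and let $\mu_i$ be the eigenvalues of $X+\sqrt T\,\Gamma$. Then, for large $N$:
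\begin{enumerate}
\item[(i)] $c\le\widetilde\rho\le C$ on $(E-L/2,E+L/2)$.
\item[(ii)] If $|\gamma_i-E|<L/2$, then $|\mu_i-\gamma_i|\le N^{-9/10}$ with overwhelming probability.
\item[(iii)] If also $\eps N\le i\le(1-\eps)N$, then for $\varphi\in C_0^\infty(\R^k)$,
\[
\E\,\varphi\Bigl(N\widetilde\rho(\gamma_i)\,(\mu_{i+a}-\mu_{i+a-1})_{a=1}^k\Bigr)=\int\varphi\,dp_k+o(1).
\]
\item[(iv)] For each real unit vector $q$, with overwhelming probability
\[
|\inner q{(X+\sqrt T\,\Gamma-z)^{-1}q}|\le C/T
\]
for all $z$ with $|\re z-E|\le L/4$ and $\im z=N^{-1+\eps}$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) follow from Lemma 3.2 and Theorem 3.5 of \cite{LY}; they are restated in this normalization in \cite[\S2.1]{BHY}. Part (iii) is \cite[Theorem 2.5]{LY} combined with the definition of $p_k$. Part (iv) follows from Theorem 2.1 and Proposition 2.2 of \cite{BHY}, and it is needed only in \S6. The statements hold along every sequence of admissible $X,E,i,q$. Hence they are uniform in these data when $c_0$, $D$, $\eps$ and $\varphi$ are fixed.

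In the next proposition no regularity is assumed.

\begin{proposition}\label{RM}
Fix $D$ and $\varphi\in C_0^\infty(\R^k)$. Let $A$ be a deterministic symmetric matrix satisfying \eqref{A}, and let $\calQ$ be a set of at most $N^D$ real unit vectors. Let $\mu_i$ be the eigenvalues of $M=A+\Gamma$. With overwhelming probability, uniformly in $A$ and $\calQ$, there are a set of integers $I\subset[\eps N,(1-\eps)N]$ with $|I|\ge(1-6\eps)N$ and numbers $r_i\in[c,C]$, $i\in I$, such that
\begin{equation}\label{a}
\Bigl|\frac1N\sum_{i\in I}\Bigl\{\varphi\bigl(Nr_i(\mu_{i+a}-\mu_{i+a-1})_{a=1}^k\bigr)-\int\varphi\,dp_k\Bigr\}\Bigr|\le\eps,
\end{equation}
and, for all $i\in I$,
\begin{gather}
Nr_i(\mu_{i+b}-\mu_i)=(1+o(1))\,b\qquad(\sqrt N/2\le b\le\sqrt N),\label{b}\\
\norm{\1_{[\mu_i-1/N,\,\mu_i+1/N]}(M)\,q}^2\le N^{-1+4\eps}\qquad(q\in\calQ).\label{c}
\end{gather}
\end{proposition}

\begin{proof}
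Write $M=X+\sqrt T\,\Gamma_2$ with $X=A+\sqrt{1-T}\,\Gamma_1$, where $\Gamma_1,\Gamma_2$ are independent GOE matrices. Let $m$ and $\rho$ be the Stieltjes transform and the density of $\nu_A\boxplus\mathrm{sc}_{1-T}$. By Lemma \ref{holder}, $\im m$ is bounded and $\frac13$-H\"older continuous on the closed upper half-plane, with absolute constants. By Lemma \ref{law}, with overwhelming probability $\norm{\Gamma_1}\le3$ and
\begin{equation}\label{mX}
|m_X(z)-m(z)|\le N^{-1/3}\qquad(|\re z|\le D+6,\quad y_*\le\im z\le10).
\end{equation}
We fix such a $\Gamma_1$ and use the notation $\widetilde\rho,\gamma_i$ of Theorem \ref{DBM}.

The Stieltjes transform $\widetilde m$ of $\widetilde\rho$ satisfies $\widetilde m(E)=m_X(E+T\widetilde m(E))$ wherever $\widetilde\rho(E)>0$, and $|T\widetilde m|\le\sqrt T$. Suppose that $|E|\le D+5$ and that $\widetilde\rho(E)$ exceeds a fixed positive constant. Since $T/y_*\to\infty$, the point $E+T\widetilde m(E)$ lies in the region of \eqref{mX}. It follows that
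\begin{equation}\label{dens}
\widetilde\rho(E)=\rho(E)+o(1).
\end{equation}

Put $\rho_0=\eps/(4D+16)$ and $r_i=\widetilde\rho(\gamma_i)$, and define
\[
I=\{\,i\in[\eps N,(1-\eps)N]\ :\ |\gamma_i|\le D+4,\ r_i\ge\rho_0\,\}.
\]
By Weyl's inequality, $X$ has at most $2\eps N$ eigenvalues outside $[-D-3,D+3]$. By the last assertion of Lemma \ref{holder}, at most $2\eps N+2$ indices have $|\gamma_i|>D+4$. The same lemma shows that $\widetilde\rho^{\,3}$ has Lipschitz constant $CT^{-2}=o(N)$. So $r_i<\rho_0$ forces $\gamma_{i+1}-\gamma_i\ge1/(2\rho_0N)$, and this can occur for at most $\eps N+2$ indices with $|\gamma_i|\le D+4$. Thus $|I|\ge(1-6\eps)N$.

Let $i\in I$. By \eqref{dens} and H\"older continuity, $r_i\le C$ and $\rho\ge\rho_0/2$ on an interval of fixed length centered at $\gamma_i$. The function $\im m/\pi$ is the Poisson integral of $\rho$. So by \eqref{mX} the matrix $X$ is regular at $\gamma_i$, with $c_0$ depending only on $\rho_0$. We may therefore apply Theorem \ref{DBM} with $E=\gamma_i$.

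By (i), the relation \eqref{dens} holds within distance $L/2$ of $\gamma_i$, and so $\widetilde\rho=r_i+o(1)$ there. Hence $Nr_i(\gamma_{i+b}-\gamma_i)=(1+o(1))b$, and (ii) gives \eqref{b}. With $y=N^{-1+\eps}$, the left side of \eqref{c} is at most $2y\im\inner q{(M-\mu_i-\mathrm{i}y)^{-1}q}$. By (ii) and (iv) this is at most $CN^{-1+3\eps}$. A union bound over $i$ and $q$ proves \eqref{c}.

Finally, let $\Phi(M)$ be the quantity inside the absolute value in \eqref{a}. The set $I$ and the numbers $r_i$ depend only on $X$, so (iii) shows that the expectation of $\Phi$ with respect to $\Gamma_2$ is $o(1)$. By the Hoffman--Wielandt inequality,
\[
|\Phi(M)-\Phi(M')|\le C\sum_i|\mu_i-\mu_i'|\le C\sqrt N\,\norm{M-M'}_\HS .
\]
The matrix $\sqrt T\,\Gamma_2$ is $\sqrt{2T/N}$ times a standard Gaussian vector, so $\Phi$ is a $C\sqrt T$-Lipschitz function of that vector. By Gaussian concentration, \eqref{a} fails with probability at most $2e^{-c\eps^2/T}$.
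\end{proof}

\subsection{Conclusion of the proof}

Assume \eqref{K}, and let $\varphi\in C_0^\infty(\R^k)$ with $|\varphi|\le1$. By Propositions \ref{divisible} and \ref{tight}, we may condition on $(V',A)$ and apply Proposition \ref{RM}.

Let $i\in I$ and $j=J_n+i$. For large $n$ we have $\sqrt N/2\le b_j\le\sqrt N$, and all the eigenvalues occurring in \eqref{unfold} belong to the $n$-th cluster. By \eqref{cluster} and \eqref{b},
\[
s_j^{(k)}=(1+o(1))\,Nr_i\,(\mu_{i+a}-\mu_{i+a-1})_{a=1}^k+O(1/N).
\]
The function $\varphi$ is Lipschitz with compact support, and at most $6\eps N$ indices lie outside $I$. So \eqref{a} gives a threshold $n_0(K,\eps,\varphi)$ such that
\begin{equation}\label{final}
\mathbb P\Bigl(\Bigl|\frac1N\sum_{i=1}^N\varphi\bigl(s_{J_n+i}^{(k)}\bigr)-\int\varphi\,dp_k\Bigr|>14\eps\Bigr)\le N^{-2}
\end{equation}
for all $n\ge n_0$ and all exponents satisfying \eqref{K}.

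For each $k$ choose a countable set of such $\varphi$ that is dense in the unit ball of $C_0(\R^k)$. List all the resulting pairs $(\eps,\varphi)$, with $\eps$ rational, as $(\eps_p,\varphi_p)$, $p=1,2,\ldots$. Choose integers $n_5<n_6<\cdots$ with
\[
n_K\ge\max_{p\le K}n_0(K,\eps_p,\varphi_p).
\]
Let $\kappa_j^*$ be the largest $K$ with $2n_K\le j$, or $5$ if there is none.

Suppose that the exponents $\kappa_j$ are as in Theorem \ref{Main}. For all large $n$, condition \eqref{K} holds with $K=\kappa_{2n}^*$, and $n\ge n_K$. So for each $p$ the bound \eqref{final} holds for $(\eps_p,\varphi_p)$ and all large $n$. By the Borel--Cantelli lemma, almost surely the empirical distribution of $s_j^{(k)}$ over the $n$-th cluster converges vaguely to $p_k$, for every $k$. Since $p_k$ is a probability measure, the convergence extends to bounded continuous test functions. Averaging over the clusters gives \eqref{goe}, because the last incomplete cluster contains only $O(\sqrt J)$ indices. \qed

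\section{A bound for the eigenfunctions}

Let $(u_j)$ be a real orthonormal basis with $Hu_j=\lambda_ju_j$. Since $\int|x|^2u_j^2\le\lambda_j+C$, half of the mass of $u_j$ lies in a disc of area $O(\lambda_j)$. Hence $\norm{u_j}_\infty\ge c\lambda_j^{-1/2}$ for large $j$.

For $V=0$ the sharp upper bound is $\norm{u_j}_\infty\le C$ \cite{KT}, while randomly chosen bases of the degenerate eigenspaces attain the lower bound up to a logarithm \cite{PRT}. Our operators come close to the lower bound for every choice of eigenbasis.

\begin{theorem}
The sequence $\kappa_j^*$ in Theorem \ref{Main} can be chosen so that the following also holds almost surely. For every eigenbasis $(u_j)$,
\[
\norm{u_j}_\infty=\lambda_j^{-1/2+o(1)}
\]
along a set of indices $j$ of density one.
\end{theorem}

\begin{proof}
Assume \eqref{K}. Define $q_x\in\calH_n$ by $(Uv)(x)=\inner{q_x}v$. By \eqref{p1}, $\norm{q_x}^2=\Pi(x,x)\le C$. Take an $N^{-4}$-net of the disc $|x|\le N^4$ with $O(N^{16})$ points. Let $\calQ$ consist of the corresponding nonzero vectors $q_x$, normalized. This set depends only on $V'$, so we may use it in Proposition \ref{RM}.

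Let $i\in I$, and let $u$ be a normalized eigenfunction with eigenvalue $\lambda=\lambda_{J_n+i}$. From $(H'-\lambda)u=-Zu$ we get
\[
\norm{(1-\Pi)u}_2\le2\norm Z_\infty,\qquad\norm{H_0(1-\Pi)u}_2\le CN\norm Z_\infty .
\]
By the Sobolev embedding, $\norm{H_0f}_2$ controls both the $C^{1/2}$ norm of $f$ and $\sup|x|^{1/2}|f|$. In particular, \eqref{Z} gives $\norm{(1-\Pi)u}_\infty\le CN^{-5/2}$.

The vector $v=U^*u$ satisfies $U^*(H-\lambda)Uv=-U^*Z(1-\Pi)u$. By \eqref{Z} and \eqref{cluster}, $\norm{(M-\mu_i)v}\le CN^{-2}$. So the spectral component of $v$ outside $[\mu_i-1/N,\mu_i+1/N]$ has norm at most $C/N$. By \eqref{c},
\[
|\Pi u(x)|=|\inner{q_x}v|\le CN^{-1/2+2\eps}
\]
at the points of the net. Since $\norm{H_0\Pi u}_2\le CN$, the same bound holds between these points and outside the disc.

Thus, with overwhelming probability, $\norm{u_j}_\infty\le\lambda_j^{-1/2+3\eps}$ for all but $6\eps N$ indices of the $n$-th cluster. We increase the thresholds $n_0$ of \S5.2 so that this event also fails with probability at most $N^{-2}$. Then almost surely, for each rational $\eps$, the indices violating the bound have upper density at most $6\eps$. These exceptional sets grow as $\eps$ decreases, apart from finitely many indices, so each has density zero. A diagonal choice of $\eps=\eps(j)\to0$ completes the proof.
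\end{proof}

\appendix

\section{Free convolution with the semicircle law}\label{app}

Let $\nu$ be a compactly supported probability measure with Stieltjes transform $m_\nu$, and let $t>0$. For $\im z>0$, the Stieltjes transform $m(z)$ of $\nu\boxplus\mathrm{sc}_t$ is the unique solution with $\im m>0$ of
\[
m=m_\nu(z+tm).
\]
It extends continuously to $\R$, where $\im m/\pi$ is the density \cite{Bi}. The two lemmas below are standard. We include proofs because we need constants that do not depend on $\nu$.

\begin{lemma}[cf.\ \cite{Bi}]\label{holder}
We have $|m|\le t^{-1/2}$, and $(\im m)^3$ is Lipschitz with constant $3/(2t^2)$. The mass of $\nu\boxplus\mathrm{sc}_t$ outside $[-R-2\sqrt t,R+2\sqrt t]$ is at most the mass of $\nu$ outside $[-R,R]$.
\end{lemma}

\begin{proof}
Let $g(x)=(x-z-tm)^{-1}$. Since $\im m=(\im z+t\im m)\int|g|^2d\nu$, we have $t\int|g|^2d\nu<1$. This gives the bound on $|m|$. With $F=\int g^2d\nu$ we have $m'=F/(1-tF)$, and
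\[
\re(1-tF)\ge2t\int(\im g)^2d\nu\ge2t(\im m)^2 .
\]
Hence $(\im m)^2|m'|\le1/(2t^2)$, which gives the Lipschitz bound. For the last assertion, $\nu\boxplus\mathrm{sc}_t$ is the law of a sum $a+s$ in a tracial von Neumann algebra, where $a$ has law $\nu$ and $\norm s=2\sqrt t$. Weyl's inequality applies to this sum.
\end{proof}

\begin{lemma}\label{law}
Fix $R$. Let $A$ be any real symmetric matrix, $\nu=\nu_A$, $0<t\le1$ and $X=A+\sqrt t\,\Gamma$. With overwhelming probability, uniformly in $A$ and $t$,
\[
|m_X(z)-m(z)|\le N^{-1/3}\qquad(|\re z|\le R,\quad N^{-1/10}\le\im z\le10).
\]
\end{lemma}

\begin{proof}
Let $y=\im z$, $G=(X-z)^{-1}$ and $\widehat m=\E\,m_X(z)$. As a function of the standard Gaussians in $\Gamma$, the quantity $m_X(z)$ has Lipschitz constant $C/(Ny^2)$. Gaussian integration by parts therefore gives
\[
(A-z-t\widehat m)\,\E G=1+t\,\E\bigl[(m_X-\widehat m)G\bigr]+\frac tN\,\E G^2=1+O\Bigl(\frac1{Ny^3}\Bigr)
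\]
in operator norm. Hence $\widehat m=m_\nu(z+t\widehat m)+e$ with $|e|\le C/(Ny^4)\le y/2$.

The number $\widehat m-e$ has positive imaginary part and solves the defining equation at the point $z+te$. So $\widehat m-e=m(z+te)$. Since $|m'(\zeta)|\le(\im\zeta)^{-2}$, we obtain
\[
|\widehat m-m(z)|\le\frac C{Ny^6}\le CN^{-2/5}.
\]
Gaussian concentration for $m_X(z)$ and a union bound over a net in $z$ finish the proof.
\end{proof}

\begin{thebibliography}{WVFS}

\bibitem[AEK]{AEK} O. Ajanki, L. Erd\H os and T. Kr\"uger, \emph{Local spectral statistics of Gaussian matrices with correlated entries}, J. Stat. Phys. 163 (2016).

\bibitem[Bi]{Bi} P. Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. 46 (1997).

\bibitem[BGS]{BGS} O. Bohigas, M.-J. Giannoni and C. Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. 52 (1984).

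\bibitem[BHY]{BHY} P. Bourgade, J. Huang and H.-T. Yau, \emph{Eigenvector statistics of sparse random matrices}, Electron. J. Probab. 22 (2017); arXiv:1609.09022.

\bibitem[DYYY]{DYYY} S. Dubova, K. Yang, H.-T. Yau and J. Yin, \emph{Delocalization of two-dimensional random band matrices}, preprint, 2025.

\bibitem[EY]{EY} L. Erd\H os and H.-T. Yau, \emph{Gap universality of generalized Wigner and $\beta$-ensembles}, J. Eur. Math. Soc. 17 (2015).

\bibitem[GUW]{GUW} V. Guillemin, A. Uribe and Z. Wang, \emph{Band invariants for perturbations of the harmonic oscillator}, J. Funct. Anal. 263 (2012).

\bibitem[HPUV]{HPUV} G. Hernandez-Duenas, S. P\'erez-Esteva, A. Uribe and C. Villegas-Blas, \emph{Perturbations of the Landau Hamiltonian: Asymptotics of eigenvalue clusters}, arXiv preprint, November 2019.

\bibitem[J]{J} K. Johansson, \emph{Universality of the local spacing distribution in certain ensembles of Hermitian Wigner matrices}, Comm. Math. Phys. 215 (2001).

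\bibitem[KT]{KT} H. Koch and D. Tataru, \emph{$L^p$ eigenfunction bounds for the Hermite operator}, Duke Math. J. 128 (2005).

\bibitem[KVV]{KVV} E. Kritchevski, B. Valk\'o and B. Vir\'ag, \emph{The scaling limit of the critical one-dimensional random Schr\"odinger operator}, Comm. Math. Phys. 314 (2012).

\bibitem[LY]{LY} B. Landon and H.-T. Yau, \emph{Convergence of local statistics of Dyson Brownian motion}, Comm. Math. Phys. 355 (2017); arXiv:1504.03605.

\bibitem[Me]{Me} M. L. Mehta, \emph{Random Matrices}, 3rd ed., Elsevier, 2004.

\bibitem[Mo]{Moy} J. Moy, \emph{Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels}, arXiv:2610.09869.

\bibitem[NY]{NY} R. G. Newton and B.-L. Young, \emph{Measurability of the spin density matrix}, Ann. Physics 49 (1968).

\bibitem[O1]{O1} OpenAI, \emph{GOE bulk universality for fixed-degree random regular graphs}, preprint, 2026, github.com/openai/math.

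\bibitem[O2]{O2} OpenAI, \emph{Fixed-energy universality for weak Anderson disorder on random regular graphs}, preprint, 2026, github.com/openai/math.

\bibitem[PRT]{PRT} A. Poiret, D. Robert and L. Thomann, \emph{Random-weighted Sobolev inequalities on $\R^d$ and application to Hermite functions}, Ann. Henri Poincar\'e 16 (2015).

\bibitem[PRV]{PRV} A. Pushnitski, G. Raikov and C. Villegas-Blas, \emph{Asymptotic density of eigenvalue clusters for the perturbed Landau Hamiltonian}, Comm. Math. Phys. 320 (2013).

\bibitem[R1]{R1} Z. Rudnick, \emph{What is quantum chaos?}, Notices Amer. Math. Soc. 55 (2008).

\bibitem[R2]{R2} Z. Rudnick, \emph{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. 33 (2023).

\bibitem[Sz]{Sz} G. Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

\bibitem[VV]{VV} B. Valk\'o and B. Vir\'ag, \emph{Random Schr\"odinger operators on long boxes, noise explosion and the GOE}, Trans. Amer. Math. Soc. 366 (2014).

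\bibitem[W]{W} A. Weinstein, \emph{Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. 44 (1977).

\bibitem[WVFS]{WVFS} H. Wu, M. Valli\`eres, D. H. Feng and D. W. L. Sprung, \emph{Gaussian-orthogonal-ensemble level statistics in a one-dimensional system}, Phys. Rev. A 42 (1990).

\end{thebibliography}

\end{document}
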